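\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{Definition}[subsection]{\bf Definition}
\numberwithin{equation}{subsection}

\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Sym}{\operatorname{Sym}}
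\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\lr}{\longrightarrow}

\begin{document}

\title[Splitting Degrees for Spin Groups]
{Splitting Degrees Exceed the Torsion Index for Almost All Spin Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Grothendieck's torsion index does not bound the least degree of a splitting
field of a $\Spin_n$-torsor, for all $n$ outside an explicit set of density zero.
For these $n$, in characteristic $0$ or $2$, the degree of every splitting field of the generic
torsor is at least twice the greatest common divisor of all such degrees.
Thus Totaro's question on zero-cycles has a negative answer for the generic torsors
of almost all spin groups.
\end{abstract}

\maketitle

\section{Introduction}

In 1958 Grothendieck attached to each split reductive group $G$ a positive integer $\tau(G)$,
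the {\it torsion index}, and proved that for every $G$-torsor over a field, the greatest common
divisor of the degrees of the finite splitting fields divides $\tau(G)$ \cite{Gr58}.
That greatest common divisor is the {\it index} of the torsor.
For a central simple algebra the index is itself the degree of a splitting field.
Tits studied the corresponding problem for the other simple groups in \cite{Ti92}:
find the best $d$ such that every $G$-torsor is split by a single extension of degree dividing $d$.
Totaro asked in \cite[Question 0.2]{To04} whether, in particular, a torsor with a zero-cycle of degree $d$
always has a closed point of degree dividing $d$.
A positive answer for $G$ solves Tits's problem with $d=\tau(G)$.

The value $d=\tau(G)$ is correct for every split simply connected simple group that is not a spin group.
Types $A$ and $C$ have no nontrivial torsors, and for $G_2$, $F_4$, $E_6$, $E_7$, and $E_8$
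there are splitting fields of degree dividing $2$, $6$, $6$, $12$, and $2880$, respectively;
see \cite{Ti92}, \cite{To04}, and \cite{To05b}.
For the spin groups the problem concerns quadratic forms of trivial discriminant and Clifford invariant.
Put
\[N=\frac{\ell(\ell+1)}2,\qquad s_\ell=\lfloor\log_2(N+1)\rfloor,\]
and call $\ell$ {\it exceptional} if $\ell=2^e+b$ with $0\leq b\leq e-3$.
There are $O(\log^2X)$ exceptional numbers below $X$.
Totaro's computation \cite[Theorem 0.1]{To05a} shows that for all other $\ell$,
\[\tau(\Spin_{2\ell+1})=\tau(\Spin_{2\ell+2})=2^{\ell-s_\ell}.\]

We prove that for the spin groups the value $d=\tau(G)$ is almost always wrong.
Suppose $\ell\geq 6144$ is not exceptional, and $n=2\ell+1$ or $2\ell+2$.
Over a suitable extension of any field of characteristic $0$ or $2$, we construct
{\it a $\Spin_n$-torsor of index $\tau(\Spin_n)$ whose splitting fields all have degree
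at least $2\,\tau(\Spin_n)$} (Theorem~\ref{main}).
It follows that the generic torsor has the same property (Corollary~\ref{generic}).

The torsor is explicit in characteristic $2$.
Let $S$ be a multilinear polynomial in $x_1,\dots,x_\ell$ whose coefficients are generic squares.
Our torsor lifts the quadratic form
\[q=z^2+\sum_{i=1}^\ell\Big(x_iu_i^2+t\,u_iv_i+\frac{\partial S}{\partial x_i}\,v_i^2\Big)\]
over a field of Laurent series in $t$. The Clifford invariant of $q$ vanishes because $dS$ is exact.
The residue field of a splitting field determines an infinitesimal subscheme of the graph of $dS$
that lies in an affine Lagrangian subspace. We call this configuration a {\it leaf}.
A count of parameters shows that a leaf has length at most $N+1$, which accounts for the number $s_\ell$.
A splitting field of degree exactly $2^{\ell-s_\ell}$ would give more: a family of leaves of maximal
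length over a pencil of polynomials $S$, with no degenerate member.
We rule out such a family by estimating degrees of vector bundles on $\PP^1$.

Gordon-Sarney and Suresh answered Totaro's question negatively in \cite{GS18}, using specially
constructed tori and semisimple groups. Their examples do not bear on Tits's problem for split simple groups.
Positive answers were given by Garibaldi and Hoffmann for several exceptional groups \cite{GH06},
and by Ofek, Reichstein, and Scavia for torsors over fields such as
$\mathbb C((t_1))\cdots((t_r))$ \cite{ORS26}.
The lower bounds for splitting degrees that come from finite abelian subgroups \cite{RY01} or from
Chow rings \cite{To05a} are bounds for the index, so they cannot exceed $\tau(G)$.

Two ideas in our proof come from elsewhere.
Valuations of residue characteristic $2$ have been used before to study quadratic forms in
characteristic $0$, for instance by Chapman and Tignol \cite{CT19}.
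The device of differentiating a subvariety with respect to the coefficients of a generic
equation, and then comparing degrees, is that of Clemens, Ein, and Voisin
(\cite{Cl86}, \cite{Ein88}, \cite{Vo96}).

After fixing notation and constructing the torsor, we define leaves and bound their length.
We then pass from splitting fields to leaves, and compute the first variation of a leaf.
The central step is Theorem~\ref{noleaf}, which excludes leaves over the projective line.
From it we deduce the main results, and we close with the cases that the method does not reach.

\section{Preliminaries}

Spin groups are split, and torsors are taken in the flat topology.
We write $\Sym(U)$ for the space of symmetric bilinear forms on $U$, and $F^2$ for the
subfield of squares of a field $F$ of characteristic $2$.

\subsection{Specialization}\label{spec}
Let $G$ be a split reductive group. A $G$-torsor over a field is trivial if and only if its quotient
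by a Borel subgroup has a rational point. This quotient is proper.
Therefore if the generic fiber of a torsor over a valuation ring is split by a finite extension $L$,
then the special fiber is split by the residue field $\overline L$ of any extension of the valuation to $L$.
If the valuation is henselian, the residue degree divides the degree, by Ostrowski's theorem.

\subsection{Quaternion Symbols}\label{symbols}
Let $K$ be a field of characteristic $2$. For $c\in K$ and $a\in K^\times$, let $[c,a)\in\Br(K)$
be the class of the algebra generated by $\theta$ and $i$, with $\theta^2+\theta=c$, $i^2=a$, and
$i\theta i^{-1}=\theta+1$. The symbol is additive in $c$ and multiplicative in $a$,
it vanishes when $a$ is a square, and $[a,a)=0$; see \cite[Section 98]{EKM}.
The Clifford algebra of the binary form $xu^2+t\,uv+yv^2$, with $x,t\neq0$, has generators $i,j$ with
$i^2=x$, $j^2=y$, and $ij+ji=t$. Taking $\theta=ij/t$ shows that its class is $[xy/t^2,x)$.

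\subsection{Bundles on the Line}\label{bundles}
Every vector bundle on $\PP^1$ over a field is a sum of line bundles.
Hence a globally generated bundle $\cG$ satisfies $h^0(\cG)=\rk\cG+\deg\cG$.
A subsheaf $\cF$ of a trivial bundle has degree at most $0$, and we put
\[|\cF|=\rk\cF-\deg\cF\geq0.\]
If $\cF'$ is a quotient of such an $\cF$, then $\deg\cF'\geq\deg\cF$, because the kernel
has degree at most $0$.

\subsection{Truncated Polynomials}\label{trunc}
Let $O$ be a local ring of characteristic $2$, and let
\[B=O[\eta_1,\dots,\eta_s]/(\eta_1^2,\dots,\eta_s^2),\qquad\n=(\eta_1,\dots,\eta_s).\]
The monomials $\eta^A=\prod_{r\in A}\eta_r$, for $A\subset\{1,\dots,s\}$, form a basis of $B$.
The derivations $\partial/\partial\eta_r$ act on $B$, and their common kernel is $O$.
Every element of $\n$ has square zero. Therefore any lift of a basis of $\n/\n^2$ may be
used in place of the $\eta_r$, and we call such a lift a {\it system of coordinates}.

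\begin{Lemma}\label{alternating}
Suppose $O$ is a field, $s\geq1$, and $j\geq 1$.
Let $J$ be an alternating $j\times j$ matrix with entries in $\n$.
Then the kernel of $J$ on $\n^{\oplus j}$ has dimension at least $2^s-1$.
\end{Lemma}

\begin{proof}
If $j=1$ then $J=0$. Suppose $j\geq2$, and put $p=\min\{s,\binom j2\}$ and $m=\lceil p/2\rceil\geq 1$.
The dimension of the kernel is upper semicontinuous, so we may take $O$ algebraically closed and
$J$ general. If $p<s$, the entries above the diagonal are then part of a system of coordinates.
So in either case we may assume that the entries lie in $\mathfrak a=(\eta_1,\dots,\eta_p)$.
Then $J$ maps $(\mathfrak a^m)^{\oplus j}$ into $(\mathfrak a^{m+1})^{\oplus j}$, and its kernel has
dimension at least
\[j\dim(\mathfrak a^m/\mathfrak a^{m+1})=j\,2^{s-p}\binom pm\geq\frac{j\,2^s}{\sqrt{2p+2}}\geq2^s.\]
The first inequality follows from $\binom{2m}m\geq4^m/(2\sqrt m)$, and the second from
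$2p+2\leq j^2-j+2\leq j^2$.
\end{proof}

\section{Basic Setup}

\subsection{}\label{setup}
Fix $\ell\geq3$, and let $N$ and $s_\ell$ be as in the introduction.
Let $\kappa$ be an algebraically closed field of characteristic $2$.
Choose independent variables $x_1,\dots,x_\ell$, $\gamma$, and $\sigma_A,\sigma'_A$,
where $A$ runs over the subsets of $\{1,\dots,\ell\}$ with at least three elements.
We use the following notation.
\begin{enumerate}[\quad $\circ$]
\item $k=\kappa(x,\gamma,\sigma,\sigma')$, $K=k((t))$, and $\lambda=\gamma^2$.
\item $S=\sum_A(\sigma_A+\gamma\sigma'_A)^2x^A$, a polynomial in $x$ with coefficients in $k^2$,
and $y_i=\partial S/\partial x_i$.
\item $q=z^2+\sum_{i=1}^\ell(x_iu_i^2+t\,u_iv_i+y_iv_i^2)$, a quadratic form over $K$.
\item $k_1=\kappa(x,\sigma^2,\sigma^{\prime2})$ and $E=k^2(x)=k_1(\lambda)$, so that $[E:k^2]=2^\ell$.
\item $V=\F_2^\ell$ and $W=V\oplus V^*$, with the symplectic form
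$\omega((v,\phi),(v',\phi'))=\phi(v')+\phi'(v)$.
\item $R=\F_2[\varepsilon_1,\dots,\varepsilon_\ell]/(\varepsilon_1^2,\dots,\varepsilon_\ell^2)$,
with maximal ideal $\m$.
\end{enumerate}
We regard the $\varepsilon_i$ as the coordinates on $V$. For $g\in R$, the gradient $\nabla g$ lies in
$V^*\otimes R$. Both $R$ and $\nabla$ are compatible with extension of scalars and linear changes of coordinates.

Let $f$ be the sum of the terms of degree at least $3$ in $\varepsilon$ of $S(x+\varepsilon)$. Then
\begin{equation}\label{taylor}
\nabla S(x+\varepsilon)=y+C\varepsilon+\nabla f(\varepsilon)
\end{equation}
for an alternating matrix $C$ over $E$. We have $f=a+\lambda b$, where
$a=\sum a_A\varepsilon^A$ and $b=\sum b_A\varepsilon^A$ lie in $\m^3\otimes k_1$.
The $a_A$ and $b_A$ are obtained from the $\sigma_A^2$ and $\sigma_A^{\prime2}$ by a unitriangular
linear substitution over $\kappa(x)$. Hence they are algebraically independent generators of
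$k_1$ over $\kappa(x)$.

\begin{Proposition}\label{torsor}
For $n=2\ell+1$ and for $n=2\ell+2$, there is a $\Spin_n$-torsor over $K$ such that
$q$ has a totally isotropic subspace of dimension $\ell$ over each of its splitting fields.
\end{Proposition}

\begin{proof}
The form $q$ is nondegenerate with trivial half-discriminant, so it defines an $\SO_{2\ell+1}$-torsor.
The obstruction to lifting this torsor to $\Spin_{2\ell+1}$ is the Brauer class of the even Clifford
algebra $C_0(q)$, which is the tensor product of the Clifford algebras of the $\ell$ binary summands.
Put $m_A=(\sigma_A+\gamma\sigma'_A)^2x^A/t^2$. Then $x_iy_i/t^2=\sum_{A\ni i}m_A$, and by \eqref{symbols},
\[[C_0(q)]=\sum_A\sum_{i\in A}[m_A,x_i)=\sum_A[m_A,x^A)=\sum_A[m_A,m_A)=0.\]
Any lift has the required property for $n=2\ell+1$.
For $n=2\ell+2$, induce the lift along $\Spin_{2\ell+1}\subset\Spin_{2\ell+2}$.
The associated form restricts to $q$ on a hyperplane, and a totally isotropic subspace of dimension
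$\ell+1$ meets that hyperplane in dimension at least $\ell$.
\end{proof}

\section{Leaves}

Whenever an integer $s$ is under discussion, we put $M=2^s$.

\begin{Definition}\label{leaf}
Let $O$ be a local ring of characteristic $2$, possibly a field, and let $f\in\m^3\otimes O$.
An {\it $s$-leaf of $f$ over $O$} is a pair $(B,\Lambda)$ with the following properties.
\begin{enumerate}[\rm(a)]
\item\label{leafa}
$B$ is a quotient algebra of $R\otimes O$ of the form \eqref{trunc}, with $\n$ the image of $\m\otimes O$.
\item
$\Lambda$ is a Lagrangian direct summand of $W\otimes O$.
\item
If $X\in V\otimes\n$ is the image of $(\varepsilon_1,\dots,\varepsilon_\ell)$, then
$P:=(X,\nabla f(X))$ lies in $\Lambda\otimes B$.
\end{enumerate}
The {\it tangent space} of the leaf is $T=(\n/\n^2)^*$, a direct summand of $V\otimes O$ of rank $s$.
\end{Definition}

Since $\nabla f(X)$ has entries in $\n^2$, reduction of $P$ modulo $\n^2$ shows that $T\subset\Lambda$.

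Suppose $O$ is a field, and let $U$ be the projection of $\Lambda$ to $V\otimes O$.
Then there is a unique $Q\in\Sym(U)$ with
\begin{equation}\label{lagr}
\Lambda=\{(v,\phi):v\in U,\ \phi|_U=Q(v,\cdot)\}.
\end{equation}
Thus $\Lambda$ meets $V^*\otimes O$ in $U^\perp$, and it meets $V\otimes O$ in the radical of $Q$.

\begin{Lemma}\label{rank}
Let $\Omega$ be a field, let $B$ be as in Definition~\ref{leaf}\eqref{leafa} over $\Omega$,
and let $U\subset V\otimes\Omega$ be a subspace of dimension $d$ with $X\in U\otimes B$.
Then the linear map
\[\Theta:\Sym(U)\oplus(\m^3\otimes\Omega)\lr U^*\otimes\n,\qquad
(Q,g)\longmapsto Q(X,\cdot)+\nabla g(X)|_U\]
has rank at least $(d-s+1)(M-1)$.
\end{Lemma}

\begin{proof}
Choose linear coordinates so that $U$ is spanned by the first $d$ basis vectors, and
$\eta_r=X_r$, for $r\leq s$, is a system of coordinates of $B$.
For $s<j\leq d$, write $X_j=h_j(\eta)$, and put $z_j=\varepsilon_j+h_j(\varepsilon_1,\dots,\varepsilon_s)$.
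Then $z_j(X)=0$.

The gradient of a square-free quadratic polynomial is given by an alternating matrix.
Hence the image of $\Theta$ contains $\nabla g(X)|_U$ for every $g\in\m^2\otimes\Omega$.
Take $g=z_j\varepsilon^A$ with $\emptyset\neq A\subset\{1,\dots,s\}$.
Among the last $d-s$ components of $\nabla g(X)|_U$, the one with index $j$ is $\eta^A$ and the others vanish.
So the image projects onto a space of dimension $(d-s)(M-1)$ in those components.

The image also contains the vectors $\nabla\eta^A$ with $|A|\geq2$, and, from diagonal $Q$, the $s$ vectors
whose only nonzero component is $\eta_r$ in position $r$.
These $M-1$ vectors have their last $d-s$ components zero.
They are linearly independent, since no two involve the same monomial in the same component.
\end{proof}

\begin{Proposition}\label{length}
In the situation of \eqref{setup}, if $f$ has an $s$-leaf over some extension field of $E$,
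then $s\leq s_\ell$.
\end{Proposition}

\begin{proof}
Let $U$ and $Q$ be as in \eqref{lagr}, with $d=\dim U$.
The subspace $U$ is defined over a field of transcendence degree at most $d(\ell-d)$ over $\F_2$.
In the notation of the preceding proof, $B$ is then determined by the $(d-s)(M-1)$ coefficients of the $h_j$.
So $\Theta$ is defined over a field of transcendence degree at most $d(\ell-d)+(d-s)(M-1)$.
The pair $(Q,f)$ lies in the kernel of $\Theta$, and the coefficients of $f$ are algebraically independent.
By Lemma~\ref{rank},
\[\dim\m^3\leq d(\ell-d)+(d-s)(M-1)+\binom{d+1}2+\dim\m^3-(d-s+1)(M-1).\]
Therefore $M-1\leq d(\ell-d)+\binom{d+1}2=N-\binom{\ell-d+1}2\leq N$.
\end{proof}

\section{From Splitting Fields to Leaves}

\begin{Proposition}\label{residue}
In the situation of \eqref{setup}, let $L/K$ be a finite extension over which $q$ has a totally
isotropic subspace of dimension $\ell$. Let $\overline L$ be its residue field, and put
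\[L_0=\overline L^{\,2},\qquad E'=L_0(x),\qquad[E':L_0]=2^s.\]
Then $f$ has an $s$-leaf over $E'$ with $B=E'\otimes_{L_0}E'$ and $X=x\otimes1+1\otimes x$, and
\[[\overline L:k]=2^{\ell-s}\,[E':E].\]
\end{Proposition}

\begin{proof}
Intersect the isotropic subspace with the standard lattice over the valuation ring of $L$.
The result is a direct summand of rank $\ell$ on which both $q$ and $t^{-1}$ times its polar form vanish.
Its reduction is a subspace of $\overline L^{\,2\ell+1}$ of dimension $\ell$ on which
\[z^2=\sum_i(x_iu_i^2+y_iv_i^2)\qquad\text{and}\qquad\sum_i(u_iv_i'+u_i'v_i)=0.\]
By the first equation, forgetting $z$ is injective on this subspace.
Therefore the vectors $((v_i^2)_i,(u_i^2)_i)$ form a Lagrangian subspace $\Lambda_0\subset W\otimes L_0$, and
\begin{equation}\label{squares}
\omega((x,y),\Lambda_0)\subset L_0.
\end{equation}

View $B=E'\otimes_{L_0}E'$ as an $E'$-algebra through the left factor.
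It is generated by the components of $X$.
It has the form \eqref{trunc}, because $s$ of the $x_i$ form a $2$-basis of $E'/L_0$.
The coefficients of $S$ lie in $k^2\subset L_0$, so $1\otimes y=\nabla S(x\otimes1+X)$. By \eqref{taylor},
\[(x,y)\otimes1+1\otimes(x,y)=(X,\,CX+\nabla f(X)).\]
By \eqref{squares} this vector is orthogonal to $\Lambda_0$, so it lies in $\Lambda_0\otimes_{L_0}B$.
Let $\Lambda$ be the image of $\Lambda_0\otimes_{L_0}E'$ under the symplectic automorphism
$(v,\phi)\mapsto(v,\phi+Cv)$. Then $(B,\Lambda)$ is an $s$-leaf of $f$.

Finally, $[L_0:k^2]=[\overline L:k]$, so $2^s[\overline L:k]=[E':k^2]=2^\ell[E':E]$.
\end{proof}

\subsection{The Pencil}\label{pencil}
Let $\PP^1$ be the projective line over $k_1$ with coordinate $\lambda$. Its function field is $E$.
We regard $f=a+\lambda b$ as a global section of $\m^3\otimes\cO(1)$, where $\cO(1)$ is trivialized
by $1$ at the finite points and by $\lambda$ at infinity.
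Thus $f$ is represented at infinity by $\lambda^{-1}a+b$. Put
\[\cW=(V\otimes\cO)\oplus(V^*\otimes\cO(1)).\]
Then $\omega$ is a symplectic form on $\cW$ with values in $\cO(1)$.
An {\it $s$-leaf of $f$ over $\PP^1$} is a quotient algebra $\cB$ of $R\otimes\cO$, together with
a subbundle $\Lambda\subset\cW$, whose stalks are $s$-leaves of $f$ in these trivializations.
The tangent spaces form a subbundle $T\subset V\otimes\cO$.

The next proof contains the case of discrete valuation rings of the theorem of
Kimura and Niitsuma on $p$-bases \cite{KN82}.

\begin{Proposition}\label{extend}
If $E'=E$ in Proposition~\ref{residue}, then $f$ has an $s$-leaf over $\PP^1$.
\end{Proposition}

\begin{proof}
We have $E^2\subset k^2\subset L_0\subset E$.
Let $\cB$ be the image of $R\otimes\cO$ in the constant sheaf $B=E\otimes_{L_0}E$.
Let $O$ be the local ring of a closed point, and put $O_0=O\cap L_0$, a discrete valuation ring.

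Our line is obtained from the line over $\kappa(x^2,\sigma^2,\sigma^{\prime2})$, whose function field is $k^2$,
by adjoining the $x_i$ to the constants. This extension is purely inseparable, so
$O=(O\cap k^2)[x]$. Hence $O=O_0[x]$, and $O$ is a free $O_0$-module of rank $2^s$.
It follows that the stalk of $\cB$ is $O\otimes_{O_0}O$.

The ramification index of $O/O_0$ is $1$ or $2$, because $E^2\subset L_0$, and its product with the
residue degree is $2^s$. Lift a $2$-basis of the residue extension to $O$, and add a uniformizer of $O$ if
the ramification index is $2$. This gives elements $c_1,\dots,c_s$ with $c_r^2\in O_0$.
Their square-free monomials form a basis of $O$ over $O_0$, by Nakayama's Lemma.
Therefore $O\otimes_{O_0}O$ has the form \eqref{trunc}, with $\eta_r=c_r\otimes1+1\otimes c_r$.
Both the $\eta_r$ and the components of $X$ generate the kernel of the multiplication map,
so Definition~\ref{leaf}\eqref{leafa} holds.

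Extend $\Lambda$ to a subbundle of $\cW$ by saturation. It is Lagrangian.
The image of $P$ in the locally free sheaf $(\cW/\Lambda)\otimes\cB$ vanishes at the generic point,
and so it vanishes everywhere.
\end{proof}

\section{Variation of a Leaf}

Let $O$ be a local ring of characteristic $2$, with a derivation $\partial$, and let
$\Lambda\subset W\otimes O$ be a Lagrangian direct summand. Put
\[\beta_\partial^\Lambda(w,w')=\omega(w,\partial w')\qquad(w,w'\in\Lambda).\]
Since $\omega$ vanishes on $\Lambda$, this form is $O$-bilinear and symmetric.
It depends $O$-linearly on $\partial$.

For a leaf $(B,\Lambda)$ of $f$, let $H$ be the Hessian matrix of $f$ evaluated at $X$.
It is alternating, with entries in $\n$. We fix coordinates $\eta_r$ of $B$, and write
$D_r=\partial/\partial\eta_r$.

\begin{Lemma}\label{variation}
Let $(B,\Lambda)$ be a leaf of $f\in\m^3\otimes O$, let $\partial$ be a derivation of $O$, and put
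$g=\partial f$ and $\beta=\beta_\partial^\Lambda$.
\begin{enumerate}[\rm(a)]
\item\label{vara}
The vectors $D_rP=(D_rX,H\,D_rX)$ lie in $\Lambda\otimes B$.
\item\label{varb}
There is a $\xi\in V\otimes\n$ such that for all $w\in\Lambda\otimes B$,
\[\beta(P,w)+\omega((\xi,H\xi),w)=\omega((0,\nabla g(X)),w).\]
\item\label{varc}
$D_r(g(X))=\beta(P,D_rP)$ for $r=1,\dots,s$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part \eqref{vara} is the chain rule. Extend $\partial$ to $B$ by $\partial\eta_r=0$, and put $\xi=\partial X$.
Then $\partial P=(\xi,H\xi+\nabla g(X))$.
For $w\in\Lambda$, applying $\partial$ to $\omega(P,w)=0$ gives the identity in \eqref{varb},
and the general case follows by $B$-linearity.
For \eqref{varc}, take $w=D_rP$. The term $\omega((\xi,H\xi),w)$ vanishes because $H$ is symmetric,
and the right side is $D_r(g(X))$.
\end{proof}

Because the pencil is generic, every member of it can be varied in every direction.
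For a leaf of maximal length, this forces $\Lambda$ to meet $V$ as little as possible.

\begin{Proposition}\label{clean}
Let $(\cB,\Lambda)$ be an $s$-leaf of $f$ over $\PP^1$, and suppose $N<2M-2$.
Then in the fiber of $\cW$ at every closed point, $\Lambda\cap V=T$.
\end{Proposition}

\begin{proof}
Let $\Omega$ be the residue field of the point. In this proof $B$, $\Lambda$, $T$, and $V$ denote the fibers,
and $U$, $Q$ are as in \eqref{lagr}, with $d=\dim U$. Define
\begin{align*}
\Psi:\Sym(\Lambda)\oplus(V\otimes\n)&\lr\Hom_\Omega(\Lambda,\n)\\
(\beta,\xi)&\longmapsto\beta(P,\cdot)+\omega((\xi,H\xi),\cdot).
\end{align*}
We bound the kernel of $\Psi$ from above, and then from below.

\smallskip
\noindent{\bf I.}
The derivations $\partial/\partial a_A$ and $\partial/\partial b_A$ of $k_1$ over $\kappa(x)$ act on the local
rings of $\PP^1$, killing $\lambda$. At a finite point the first sends $f$ to $\varepsilon^A$, and at infinity
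the second does. By Lemma~\ref{variation}\eqref{varb} and linearity, the image of $\Psi$ contains
$\omega((0,\nabla g(X)),\cdot)$ for all $g\in\m^3\otimes\Omega$.
We may also take for $\beta$ the pullback of any element of $\Sym(U)$ along $\Lambda\to U$.
So the image of $\Psi$ contains the pullback of the image of $\Theta$.
By Lemma~\ref{rank}, this gives at least $(d-s+1)(M-1)$ independent maps that vanish on $U^\perp\subset\Lambda$.

On the other hand, $\Psi(0,\xi)$ restricts on $U^\perp$ to $\phi\mapsto\phi(\xi)$.
These restrictions fill $\Hom_\Omega(U^\perp,\n)$, which has dimension $(\ell-d)(M-1)$.
Therefore $\Psi$ has rank at least $(\ell-s+1)(M-1)$, and
\begin{equation}\label{upper}
\dim\ker\Psi\leq N+(s-1)(M-1).
\end{equation}

\noindent{\bf II.}
We have $\Psi(0,\xi)=0$ if and only if $(\xi,H\xi)\in\Lambda\otimes B$.
By \eqref{lagr}, this means that $\xi$ lies in the radical of the symmetric $B$-bilinear form
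$\Gamma=Q+H|_U$ on $U\otimes B$.

Suppose the radical $\Lambda\cap V$ of $Q$ has dimension $s+j$, with $j\geq1$.
Choose a complement $U_1$ to it in $U$. Then $\Gamma$ is unimodular on $U_1\otimes B$, and the orthogonal complement
$U_2$ of $U_1\otimes B$ is free of rank $s+j$, with $\Gamma(U_2,U_2)\subset\n$.
By Lemma~\ref{variation}\eqref{vara} the vectors $D_rX$ lie in the radical of $\Gamma$.
They reduce modulo $\n$ to a basis of $T$, so they span a free direct summand $T_B$ of rank $s$.
Write $U_2=T_B\oplus B^{\oplus j}$, and let $J$ be the matrix of $\Gamma$ on the second summand.

Since $H$ is alternating and $Q$ is symmetric, $\Gamma(v,v)=\sum_iQ_{ii}v_i^2$ for $v\in U\otimes B$.
Squares in $B$ lie in $\Omega$, so the diagonal entries of $J$ lie in $\Omega\cap\n=0$.
Thus $J$ is alternating, with entries in $\n$.
The kernel of $\Psi$ contains the direct sum of $\n T_B$ and the kernel of $J$ on $\n^{\oplus j}$.
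By Lemma~\ref{alternating},
\[\dim\ker\Psi\geq(s+1)(M-1).\]
With \eqref{upper} this gives $N\geq2M-2$, contrary to hypothesis.
\end{proof}

\section{Leaves over the Projective Line}

\begin{Theorem}\label{noleaf}
In the situation of \eqref{setup} and \eqref{pencil}, suppose that $M=2^s$ satisfies
\[N<2M-2\qquad\text{and}\qquad M\geq64\,s(\ell+1).\]
Then $f$ has no $s$-leaf over $\PP^1$.
\end{Theorem}

\begin{proof}
Suppose $(\cB,\Lambda)$ is such a leaf, and let $B$ be the generic fiber of $\cB$.
Call a subbundle $T'\subset V\otimes\cO$ {\it admissible} if it contains $T$ and has rank at most $16s$.
For example, $T$ is admissible. Choose an admissible $T'$ for which the positive integer
\[h=h(T'):=\rk T'-2\deg T'\]
is least, and put $\rho=\rk T'$.
In Steps I and II we show that the evaluation map $\m^3\otimes E\to B$ factors, up to an error of
small rank, through a bundle whose degree is controlled by $h$.
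In Step III we use this to construct a new admissible subbundle, and in Step IV we compare it with $T'$.

\smallskip
\noindent{\bf I.}
By Proposition~\ref{clean}, the projection $\Lambda\to V^*\otimes\cO(1)$ has constant rank $\ell-s$.
Since $T\subset\Lambda$ and $\Lambda$ is isotropic, we get an exact sequence of vector bundles
\[0\lr T\lr\Lambda\lr T^\perp(1)\lr0,\]
where $T^\perp\subset V^*\otimes\cO$ is the annihilator of $T$.
Let $\Lambda_1\subset\Lambda$ be the preimage of $T^{\prime\perp}(1)$. It has corank $\rho-s$ in $\Lambda$.
Put $\Lambda'=T'+\Lambda_1$. This is a Lagrangian subbundle of $\cW$, and it is an extension of
$T^{\prime\perp}(1)$ by $T'$. Since $\deg T^{\prime\perp}=\deg T'$, we find
\[\deg\Lambda'=2\deg T'+\ell-\rho=\ell-h.\]
Therefore $\Lambda^{\prime*}(1)\simeq\cW/\Lambda'$ has degree $h$.
It is globally generated, so it is a sum of line bundles $\cO(e_1),\dots,\cO(e_\ell)$ with $e_i\geq0$ and $\sum e_i=h$.

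Let $\cE$ be the bundle of symmetric bilinear forms on $\Lambda'$ with values in $\cO(1)$. Then
\[\cE\simeq\bigoplus_{i\leq j}\cO(e_i+e_j-1),\qquad\rk\cE=N,\qquad h^0(\cE)=(\ell+1)h.\]
The derivation $\partial_A=\partial/\partial a_A$ acts on $\cW$ and on $\cO(1)$, compatibly with $\omega$,
because it kills the transition function $\lambda$. Hence $\beta_{\partial_A}^{\Lambda'}$ is a global section of $\cE$.
Define
\[\theta:\m^3\otimes\cO\lr\cE,\qquad\theta(\varepsilon^A)=\beta_{\partial_A}^{\Lambda'},\]
and let $\cK$ and $\cG$ be its kernel and image. Since $\cG$ is globally generated, \eqref{bundles} gives
\begin{equation}\label{size}
\rk\cG\leq N<2M,\qquad\rk\cG+\deg\cG\leq(\ell+1)h.
\end{equation}

\noindent{\bf II.}
We claim that the image of the generic fiber $\cK_E$ under $g\mapsto g(X)$ satisfies
\begin{equation}\label{error}
\dim_E\{g(X):g\in\cK_E\}\leq\rho\ell.
\end{equation}
For $g=\sum g_A\varepsilon^A\in\m^3\otimes E$, the derivation $\partial_g=\sum g_A\partial_A$ of $E$ satisfies
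$\partial_gf=g$ and $\beta_{\partial_g}^{\Lambda'}=\theta(g)$.
The forms $\beta_{\partial_g}^\Lambda$ and $\beta_{\partial_g}^{\Lambda'}$ agree on $\Lambda_1$, where they are given by the
same formula. So for $g\in\cK_E$, the form $\beta_{\partial_g}^\Lambda$ vanishes on $\Lambda_1\times\Lambda_1$.
The symmetric forms on $\Lambda_E$ with this property make up a space of dimension at most $\rho\ell$.
The map $g\mapsto\beta_{\partial_g}^\Lambda$ is $E$-linear.
If $g$ is in its kernel, then every $D_r$ kills $g(X)\in\n$ by Lemma~\ref{variation}\eqref{varc}, and so $g(X)=0$.
This proves \eqref{error}.

Identify $\cG^*$ with the annihilator of $\cK$ in $(\m^3)^*\otimes\cO$.
Let $Z\subset B^*$ be the space of linear forms whose pullback to $\m^3\otimes E$ lies in $\cG_E^*$.
By \eqref{error}, $Z$ has codimension at most $16s\ell$.

\smallskip
\noindent{\bf III.}
Renumber the $\varepsilon_i$ so that $\eta_1=X_1,\dots,\eta_s=X_s$ is a system of coordinates of $B$.
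Write $V=V_0\oplus V_1$, where $V_0$ is spanned by the first $s$ basis vectors and $V_1$ by the others.
For $r\leq s$, let $t_r\in V_1\otimes E$ be the coefficient of $\eta_r$ in $(X_j)_{j>s}$. Then
\begin{equation}\label{graph}
T_E\subset(V_0\otimes E)\oplus(Et_1+\cdots+Et_s).
\end{equation}
We claim that for each $r$ there is a subsheaf $\cF^{(r)}\subset V_1\otimes\cO$ whose generic fiber contains $t_r$, with
\begin{equation}\label{small}
\rk\cF^{(r)}\leq15,\qquad|\cF^{(r)}|\leq\frac{8(\ell+1)h}M.
\end{equation}

Fix $r$. List the subsets of $\{1,\dots,s\}-\{r\}$ with at least two elements as $A_1,\dots,A_c$,
in order of nondecreasing cardinality. Here $c=M/2-s$. Consider the linear map
\[\pi:(\m^3)^*\lr V_1^{\oplus c},\qquad\pi(\mu)_i=\big(\mu(\varepsilon^{A_i}\varepsilon_j)\big)_{j>s}.\]
Let $\cH\subset V_1^{\oplus c}\otimes\cO$ be the image of $\cG^*$, and let $\cH_i$ be its intersection with the sum
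of the first $i$ summands. Projection to the $i$-th summand identifies $\cF_i=\cH_i/\cH_{i-1}$ with a
subsheaf of $V_1\otimes\cO$. By \eqref{bundles}, $\deg\cH\geq-\deg\cG$, so \eqref{size} gives
\begin{equation}\label{sums}
\sum_{i=1}^c\rk\cF_i<2M,\qquad\sum_{i=1}^c|\cF_i|\leq(\ell+1)h.
\end{equation}

Let $\mu_i\in B^*$ extract the coefficient of the monomial $\eta^{A_i}\eta_r$.
Then $\mu_i(\eta^{A_m}X_j)=0$ unless $A_m\subset A_i$, which implies $m\leq i$.
For $m=i$ the value is the $j$-th coordinate of $t_r$.
So the pullback of $\mu_i$ is sent by $\pi$ into the first $i$ summands, and has $i$-th component $t_r$.

Call $i$ {\it good} if $Z$ contains an element of $\mu_i+E\mu_1+\cdots+E\mu_{i-1}$.
For good $i$, the generic fiber of $\cF_i$ contains $t_r$.
The number of good indices is the dimension of the intersection of $Z$ with the span of the $\mu_i$,
so it is at least
\[M/2-s-16s\ell\geq M/4.\]
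All the terms in \eqref{sums} are nonnegative. Hence some good $i$ satisfies
\[\frac{\rk\cF_i}{2M}+\frac{|\cF_i|}{(\ell+1)h}<\frac8M,\]
and then $\cF^{(r)}=\cF_i$ satisfies \eqref{small}.

\smallskip
\noindent{\bf IV.}
Let $T''$ be the saturation of $(V_0\otimes\cO)\oplus(\cF^{(1)}+\cdots+\cF^{(s)})$ in $V\otimes\cO$.
It is admissible by \eqref{graph} and \eqref{small}.
Saturation does not lower degree, so $\deg T''\geq\sum_r\deg\cF^{(r)}$ by \eqref{bundles}.
By the choice of $T'$,
\[h\leq h(T'')\leq s+2\sum_{r=1}^s|\cF^{(r)}|\leq s+\frac{16s(\ell+1)}M\,h\leq s+\frac h4.\]
Therefore $\rho\leq h\leq2s$.
By \eqref{size} and \eqref{error}, the image of $\m^3\otimes E$ in $B$ now has dimension at most
\[\rk\cG+\rho\ell\leq2s(2\ell+1)<M/4.\]
But this image contains the $c\geq M/4$ monomials $\eta^{A_i}\eta_r$ of Step III, a contradiction.
\end{proof}

\begin{Lemma}\label{numerics}
If $\ell\geq6144$, then $s=s_\ell$ satisfies the hypotheses of Theorem~\ref{noleaf}.
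\end{Lemma}

\begin{proof}
By the definition of $s_\ell$ we have $M-1\leq N\leq2M-2$.
If $N=2M-2$, then $(2\ell+1)^2+15=2^{s+4}$. Reduction modulo $3$ shows that $s$ is even.
Then $2^{s/2+2}+2\ell+1$ divides $15$, which is impossible. So $N<2M-2$.

Since $M>N/2=\ell(\ell+1)/4$, the second hypothesis holds as soon as $\ell\geq256s$.
This is clear for $s\leq24$.
For $s\geq25$, the inequality $M-1\leq N$ gives $\ell\geq2^{(s+1)/2}-1\geq256s$.
\end{proof}

\section{Degrees of Splitting Fields}

\begin{Theorem}\label{main}
Let $k_0$ be a field of characteristic $0$ or $2$, let $\ell\geq6144$, and let $n=2\ell+1$ or $2\ell+2$.
There exist a field extension $F/k_0$ and a $\Spin_n$-torsor over $F$ with the following properties.
\begin{enumerate}[\rm(a)]
\item\label{maina}
Every finite splitting field has degree $m\,2^{\ell-s_\ell}$ for some integer $m\geq2$.
\item\label{mainb}
If $\ell$ is not exceptional, then the torsor has a zero-cycle of degree $\tau(\Spin_n)$,
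and each of its closed points has degree at least $2\,\tau(\Spin_n)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Suppose first that $k_0$ has characteristic $2$. In \eqref{setup}, let $\kappa$ be an algebraic closure of $k_0$.
Take $F=K$, with the torsor of Proposition~\ref{torsor}, and let $L$ be a finite splitting field.
By Proposition~\ref{residue}, $[\overline L:k]=2^{\ell-s}[E':E]$, and by Proposition~\ref{length}, $s\leq s_\ell$.
So $[\overline L:k]$ is a multiple of $2^{\ell-s_\ell}$.
If it were equal to $2^{\ell-s_\ell}$, we would have $s=s_\ell$ and $E'=E$.
Then $f$ would have an $s_\ell$-leaf over $\PP^1$ by Proposition~\ref{extend}, contrary to
Theorem~\ref{noleaf} and Lemma~\ref{numerics}.
Since $[\overline L:k]$ divides $[L:K]$, this proves \eqref{maina} in characteristic $2$.

Now suppose that $k_0$ has characteristic $0$. Extend the $2$-adic valuation of $\mathbb Q$ to an algebraic closure
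of $k_0$. The residue field $\kappa$ is algebraically closed, and we use it in \eqref{setup}.
There is a henselian valued extension $F$ of $k_0$ with residue field $K$: take the Gauss extension for a
transcendence basis of $K/\kappa$, lift the remaining algebraic extension one generator at a time, and henselize.
Since $\Spin_n$ is smooth and affine, our torsor over $K$ lifts to the valuation ring of $F$
(\cite[Expos\'e XXIV, Proposition 8.1]{SGA3}).
Let $L/F$ be a finite extension that splits the generic fiber of this lift.
By \eqref{spec}, its residue field splits the torsor over $K$, and has degree dividing $[L:F]$.
So \eqref{maina} follows from the case already treated.

If $\ell$ is not exceptional, then $\tau(\Spin_n)=2^{\ell-s_\ell}$ by \cite[Theorem 0.1]{To05a}.
The index of our torsor divides this number by Grothendieck's theorem (\cite{Gr58}; see \cite[Section 1]{To05a}),
and is a multiple of it by \eqref{maina}. This proves \eqref{mainb}.
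\end{proof}

Given an embedding $\Spin_n\subset\GL_d$ over $k_0$, the {\it generic torsor} is the generic fiber of
$\GL_d\to Y=\GL_d/\Spin_n$.

\begin{Corollary}\label{generic}
Let $k_0$, $\ell$, and $n$ be as in Theorem~\ref{main}, with $\ell$ not exceptional.
Then every splitting field of the generic $\Spin_n$-torsor over $k_0(Y)$ has degree at least $2\,\tau(\Spin_n)$.
\end{Corollary}

\begin{proof}
By Hilbert's Theorem 90, the torsor of Theorem~\ref{main} is the fiber of $\GL_d\to Y$ over a point of $Y(F)$.
Since $Y$ is smooth, there is a valuation of $F(Y)$ centered at that point with residue field $F$.
A splitting field of degree $m$ of the generic torsor gives one of degree at most $m$ over $F(Y)$.
By \eqref{spec}, the torsor over $F$ then has a splitting field of degree at most $m$.
\end{proof}

\section{Cases Left Open}

The divisibility by $2^{\ell-s_\ell}$ in Theorem~\ref{main}\eqref{maina} holds for every $\ell\geq3$, since it
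does not use Theorem~\ref{noleaf}. The bound $\ell\geq6144$ enters only through Lemma~\ref{numerics}, and we have not
tried to make it small. Our proof says nothing about base fields of odd characteristic.

For exceptional $\ell$ the torsion index is $2^{\ell-s_\ell+1}$, which equals our lower bound, so the problem
remains undecided for those $\ell$. To go further one would have to treat either leaves with $s<s_\ell$, where the
hypothesis of Proposition~\ref{clean} fails, or splitting fields with $E'\neq E$, where the leaf lives on a
cover of $\PP^1$ and Proposition~\ref{extend} does not apply.
For the same reasons, we do not know whether the least degree of a splitting field of the generic torsor,
divided by $\tau(\Spin_n)$, is unbounded as $n$ grows.

\end{document}
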